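# POLYMORPHISMS AND INCREASING UNIONS OF HYPERSMOOTH EQUIVALENCE RELATIONS

Claude

*Autonomous unpublished manuscript*

*2020 Mathematics Subject Classification:* 03E15, 22A22, 37A20.

> We study the groupoid of the polymorphism defined by a certain pair of commuting continuous open surjections of the Cantor set. Its orbit relation is an increasing union of hypersmooth Borel equivalence relations, and we show that it is not hypersmooth. The union problem for hypersmooth relations therefore has a negative answer. We deduce that hypersmoothness is a $\mathbf\Sigma^1_2$-complete property, so that it cannot be characterized by countably many obstructions.

## 1. Introduction

Recall from [3] that a Borel equivalence relation on a standard Borel space is *smooth* if its classes are the fibers of a Borel map into a standard Borel space, and *hypersmooth* if it is the union of an increasing sequence of smooth ones. When the classes are countable, hypersmooth is the same as hyperfinite.

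Given commuting maps $S$ and $T$, Exel and Renault [4] consider the transformation groupoid of the resulting action of $\mathbb N\times\mathbb N$. They also consider its subgroupoid
$$\mathcal H=\{(x,n-m,y): n,m\in\mathbb N,\ S^nT^m(x)=S^mT^n(y)\},$$
which describes the *polymorphism*, or multivalued map, $ST^{-1}$. One would like to know when the orbits of such groupoids can be approximated by smooth relations.

For a single Borel map this is always possible, by a theorem of Dougherty, Jackson and Kechris [3]. Shinko, Weilacher and Yu [10] proved the same for commuting bounded-to-one maps, which covers local homeomorphisms of a compact metrizable space. On the other hand, Wang [13] and Bursics, Imolay-Kocsis, Lyons and Vidnyánszky [2] have recently shown that two arbitrary commuting Borel maps may generate a relation which is not hypersmooth.

We address the more basic question of whether hypersmoothness is preserved by the operation which defines it. For countable classes this is the *union problem* of [3]. Let
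$$H(x)(i,n)=x(i+1,n),\qquad V(x)(i,n)=x(i,n+1)$$
be the two shifts on configurations with values in the Cantor set, and take $S=HV$ and $T=V$. Our main result (5.1) is:

*The orbit relation of $\mathcal H$ is an increasing union of hypersmooth relations, but it is not hypersmooth.*

We know of no earlier example of such a union. The fact that the whole action of $\mathbb N\times\mathbb N$ fails to be hypersmooth does not provide one, since that failure need not pass to subrelations.

Our example becomes hypersmooth wherever the growth of the configurations is even slightly controlled. From this we obtain three further results.

(i) It has a restriction which is not hypersmooth, although it is so almost everywhere for every probability measure (6.2).

(ii) A disjoint union of hypersmooth relations, indexed in a Borel way by the Cantor set, need not be hypersmooth (7.4).

(iii) Hypersmoothness is $\mathbf\Sigma^1_2$-complete (7.3). In particular it has no characterization like the one which Harrington, Kechris and Louveau [6] found for smoothness (7.4).

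The proof runs as follows. A smooth approximation of our relation gives a *clock*, which eventually recovers the parity of the integer $n-m$ above. The waiting time depends on the size of finitely many entries of the configuration. The main step is to build from it a second clock, whose waiting time depends only on the number of those entries. Zorn's Lemma then provides a clock with no waiting time, which is absurd.

Several ingredients come from earlier work. The canonical cocycle is also central to [2] and [13], and the latter likewise reduces one of its coordinates modulo two. Section 3 is the ultrafilter Ramsey theory of Louveau [9] (see [11, Chapter 7]), with proofs included. The relevance of growth bounds to the union problem was discovered by Boykin and Jackson [1]. Section 7 adapts a method of Todorčević and Vidnyánszky [12]. Frisch, Shinko and Vidnyánszky [5] used that method to show that a counter-example to the countable union problem would make hyperfiniteness $\mathbf\Sigma^1_2$-complete.

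Our maps are open surjections but not local homeomorphisms, and their uncountable fibers are essential to the argument. We do not settle the union problem for hyperfinite relations, nor the case of commuting countable-to-one maps.

## 2. The groupoid of a polymorphism

Throughout, $\mathbb N=\{0,1,2,\ldots\}$. A *witness* for an equivalence relation $E$ is a sequence of Borel maps $\varphi_n$ into a standard Borel space such that
$$x\mathrel Ey\iff \varphi_n(x)=\varphi_n(y)\ \text{ for all large } n.$$
A Borel equivalence relation is hypersmooth exactly when it has a witness. Indeed, given a witness, the relations "$\varphi_n(x)=\varphi_n(y)$ for all $n\ge m$" are smooth and increase to $E$, while the converse is clear. Hypersmoothness therefore passes to restrictions and to preimages under Borel maps. We refer to [8] for the general theory.

Let $\Sigma$ be the Cantor set and let $\Omega=\Sigma^{\mathbb N\times\mathbb N}$. The sequence $(x(i,n))_{i\in\mathbb N}$ will be called *row $n$* of $x$. Thus $H$ shifts every row, while $V$ erases row $0$. Let $R$ be the orbit relation of $\mathcal H$ for $S=HV$ and $T=V$.

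**2.1. Proposition.** *The relations*
$$R_k=\{(x,y)\in\Omega\times\Omega:\exists\, a,b\in\mathbb N,\ V^kH^a(x)=V^kH^b(y)\}$$
*are hypersmooth, they increase with $k$, and their union is $R$.*

*Proof.* By [3, Section 8], for any Borel map $F$ of a standard Borel space to itself, the relation "$F^a(x)=F^b(y)$ for some $a,b$" is hypersmooth. Taking $F=H$, we see that $R_k$ is the preimage of such a relation under $V^k$. It is clear that $R_k\subseteq R_{k+1}$.

The equation defining $\mathcal H$ reads $V^{n+m}H^n(x)=V^{n+m}H^m(y)$, so $R\subseteq\bigcup_kR_k$. Conversely, if $V^kH^a(x)=V^kH^b(y)$, then that equation holds with $n=a+k$ and $m=b+k$. ∎

We will need to list the sites of $\mathbb N\times\mathbb N$ in a specific order. Put $\Delta_t=t(t+1)/2$, and give the site $(t-n,n)$ the index
$$\Delta_t+n,\qquad 0\le n\le t.$$
These $t+1$ sites form *block $t$*. Within a block the rows are visited from the bottom up, and row $t$ makes its first appearance at the end of block $t$.

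Fixing a copy of $\mathbb N$ inside $\Sigma$, we thereby view $\mathbb N^{\mathbb N}$ as a Borel subset of $\Omega$. Let
$$X=\{x\in\mathbb N^{\mathbb N}: x\text{ is strictly increasing from some index on}\}.$$

**2.2. Proposition.** *There is a Borel map $c:R|_X\to\mathbb Z$ such that $c(x,y)=a-b$ whenever $V^kH^a(x)=V^kH^b(y)$. It satisfies $c(x,z)=c(x,y)+c(y,z)$.*

*Proof.* If also $V^{k'}H^{a'}(x)=V^{k'}H^{b'}(y)$, then for all large $n$
$$x(a+b',n)=y(b+b',n)=x(a'+b,n).$$
Since $x$ is injective off a finite set, $a-b=a'-b'$. So $c$ is well defined, and each of its level sets is a countable union of Borel sets. The cocycle identity follows by composing the defining equations. ∎

## 3. Large trees

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. The words *almost all* will refer to $\mathcal U$.

A *stem* is a finite sequence $p$ of natural numbers. We write $|p|$ for its length, $pv$ for its extension by $v\in\mathbb N$, and $x|L$ for the initial segment of $x$ of length $L$. A set $Z$ of stems is *persistent* if, for each $q\in Z$, one has $qv\in Z$ for almost all $v$.

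**3.1. Definition.** A *large tree at $p$* is a persistent set $\mathcal T$ of extensions of $p$ which contains $p$ and is closed under initial segments of length at least $|p|$. Its set of infinite branches is denoted by $[\mathcal T]$. We say that $p$ *forces* a set $A\subseteq\mathbb N^{\mathbb N}$ if $[\mathcal T]\subseteq A$ for some large tree $\mathcal T$ at $p$.

In this situation every $q\in\mathcal T$ also forces $A$. Notice that every stem forces $X$.

Given a strictly increasing $f:\mathbb N\to\mathbb N$ and $w\in\mathbb N^{\mathbb N}$, we write $w_f=w\circ f$. For a stem $\sigma$, we let $\sigma_f$ be the stem formed by the entries $\sigma(f(i))$ with $f(i)<|\sigma|$.

**3.2. Lemma.**

(i) *If $p$ forces $A$ and $B$, then it forces $A\cap B$. No stem forces the empty set.*

(ii) *$p$ forces $A$ if and only if $pv$ forces $A$ for almost all $v$. So the stems which force $A$ form a persistent set, and so do those which do not.*

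(iii) *If $Z$ is persistent and $p\in Z$, then $Z$ contains a large tree at $p$.*

(iv) *If $\mathcal T$ is a large tree at $p$, and every $q\in\mathcal T$ forces each of $A_0,A_1,\ldots$, then $p$ forces $\bigcap_nA_n$.*

(v) *If $\sigma_f$ forces $A$, then $\sigma$ forces $\{w:w_f\in A\}$.*

*Proof.* Two large trees at $p$ intersect in a large tree, and large trees have branches, whence (i). For (ii), restrict a tree at $p$ to the stems $pv$, or conversely join trees at almost all $pv$. The last assertion of (ii) uses that $\mathcal U$ is an ultrafilter. For (iii), take the extensions of $p$ all of whose initial segments of length at least $|p|$ lie in $Z$.

(iv) For $q\in\mathcal T$, choose a large tree $\mathcal T_q$ at $q$ whose branches lie in $A_0\cap\dots\cap A_{|q|}$. Consider those $r\in\mathcal T$ which belong to $\mathcal T_q$ whenever $p\subseteq q\subseteq r$. They form a large tree at $p$, because only finitely many conditions are imposed at each node. All of its branches lie in $\bigcap_nA_n$.

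(v) If $\mathcal T$ is a large tree at $\sigma_f$, then $\{\tau\supseteq\sigma:\tau_f\in\mathcal T\}$ is a large tree at $\sigma$. This is because $(\tau v)_f$ is $\tau_fv$ when $|\tau|$ is in the range of $f$, and is $\tau_f$ otherwise. ∎

For a set $Z$ of stems, consider the Borel set
$$Z^\infty=\{x\in\mathbb N^{\mathbb N}:x|L\in Z\text{ for all large }L\}.$$
If $Z$ is persistent, then each of its members forces $Z^\infty$, by (3.2.iii).

Let us call a set *measurable* if it belongs to the $\sigma$-algebra generated by the analytic sets. Preimages of measurable sets under Borel maps are measurable.

**3.3. Proposition.** *If $A\subseteq\mathbb N^{\mathbb N}$ is measurable, then every stem forces either $A$ or its complement.*

*Proof.* Call a set *decided* if it has this property. Suppose that $A$ is a union of decided sets $A_n$, and that $p$ does not force $A$. By (3.2.ii–iii) there is a large tree at $p$ none of whose members forces $A$. Its members then force every $A_n^c$, so $p$ forces $A^c$ by (3.2.iv). The decided sets thus form a $\sigma$-algebra. It contains the sets $\{x:x(i)=v\}$, and hence all Borel sets.

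Now let $A$ be the range of a continuous map $\gamma:\mathbb N^{\mathbb N}\to\mathbb N^{\mathbb N}$. For each finite sequence $s$, let $A_s$ be the image under $\gamma$ of the cylinder of $s$. Let $Z_s$ be the persistent set of stems which do not force $A_s^c$, and put
$$M_s=Z_s^\infty\setminus\bigcup_nZ_{sn}^\infty .$$

We claim that no stem forces $M_s$. Suppose that $[\mathcal T]\subseteq M_s$ for a large tree $\mathcal T$. No $r\in\mathcal T$ can force $Z_{sn}^\infty$, so $r\notin Z_{sn}$; that is, $r$ forces $A_{sn}^c$. Since $A_s=\bigcup_nA_{sn}$, it follows from (3.2.iv) that every $r\in\mathcal T$ forces $A_s^c$. Then $\mathcal T$ misses $Z_s$, contradicting $[\mathcal T]\subseteq Z_s^\infty$.

As the $M_s$ are Borel, (3.2.iv) now shows that every stem forces the complement of $M=\bigcup_sM_s$.

If $p$ does not force $A^c$, then $p\in Z_\emptyset$, so $p$ forces $Z_\emptyset^\infty\setminus M$. For $x$ in this set one finds inductively an $\alpha\in\mathbb N^{\mathbb N}$ such that $x\in Z^\infty_{\alpha|l}$ for all $l$. Every cylinder about $x$ then meets every $A_{\alpha|l}$, so $x=\gamma(\alpha)$ by continuity. Hence $p$ forces $A$. ∎

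Given a measurable function $\chi:\mathbb N^{\mathbb N}\to\mathbb Z/2$, we may therefore let $\chi[p]$ be the unique value $a$ such that $p$ forces $\{\chi=a\}$. The following is immediate from (3.2.i) and (3.2.v).

**3.4. Corollary.** *If $\sigma$ forces $\{w:\chi(w_f)+\chi(w_g)=\varepsilon\}$, then $\chi[\sigma_f]+\chi[\sigma_g]=\varepsilon$.*

## 4. Clocks

We next describe countably many ways of producing $R$-related pairs. Each is given by a triple $e=(f,g,\varepsilon)$, which we call a *test*. Here $f$ and $g$ are strictly increasing maps of $\mathbb N$, and $\varepsilon\in\mathbb Z/2$.

The first test is $e_0=(\mathrm{id},h,1)$, where
$$h(\Delta_t+n)=\Delta_{t+1}+n,\qquad 0\le n\le t.$$
Observe that $w_h=H(w)$.

For $k\ge1$, the test $e_k=(f_k,g_k,0)$ produces two configurations whose first $k$ rows are chosen separately. To define it we form a list of slots. For $t=0,1,2,\ldots$ in turn, we append:

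* a slot marked *left* for each site of block $t$ in a row $n<k$;
* then a slot marked *right* for each of these same sites;
* then a slot marked *both* for each remaining site of block $t$.

Each of the three groups is arranged by increasing row. Number the slots by $\mathbb N$. Let $f_k(i)$ be the number of the slot marked *left* or *both* which belongs to the site of index $i$. Define $g_k(i)$ in the same way, using *right* or *both*. Then $w_{f_k}$ and $w_{g_k}$ agree in all rows $n\ge k$.

The next statement is read directly from these definitions.

**4.1. Lemma.** *Let $e_k=(f,g,\varepsilon)$, let $w\in\mathbb N^{\mathbb N}$, and put $x=w_f$ and $y=w_g$. If $w\in X$, then $(x,y)\in R|_X$ and $c(x,y)\equiv\varepsilon \pmod 2$.*

*Moreover, for any $w$ and any $t\ge k$, each of the following pairs equals $(\sigma_f,\sigma_g)$ for an initial segment $\sigma$ of $w$ of length at least $t$.*

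(i) *If $k=0$: the pairs $\big(x|(\Delta_{t+1}+n),\ y|(\Delta_t+n)\big)$, for $0\le n\le t+1$.*

(ii) *If $k\geq1$: the pairs $\big(x|(\Delta_t+n),\ y|(\Delta_t+n)\big)$, for $n=0$ and for $k<n\le t+1$.*

(iii) *If $k\ge1$: the pair $\big(x|(\Delta_t+k),\ y|\Delta_t\big)$.*

**4.2. Definition.** A *clock* is a sequence of measurable functions $\chi_n:\mathbb N^{\mathbb N}\to\mathbb Z/2$ such that, for every test $(f,g,\varepsilon)$ and every $w\in X$,
$$\chi_n(w_f)+\chi_n(w_g)=\varepsilon\quad\text{for all large }n.$$

Our goal is to show that there are no clocks. We first replace them by objects which live in a compact space. Say that a function $\psi$ from stems to $\mathbb Z/2$ *passes* the test $(f,g,\varepsilon)$ at $\sigma$ if
$$\psi(\sigma_f)+\psi(\sigma_g)=\varepsilon .$$

**4.3. Definition.** A family $(Z_e)$ of sets of stems, indexed by the tests, is *regular* if

(i) each $Z_e$ is persistent,

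(ii) every stem forces each $Z_e^\infty$, and

(iii) there is a single function $\psi$ which passes each test $e$ at every $\sigma\in Z_e$.

**4.4. Proposition.** *If there is a clock, then there is a regular family.*

*Proof.* For a test $e=(f,g,\varepsilon)$, consider the measurable sets
$$C_{e,m}=\{w:\chi_n(w_f)+\chi_n(w_g)=\varepsilon\text{ for all }n\ge m\}.$$
Let $Z_e$ consist of the stems which force $C_{e,m}$ for some $m$. This set is persistent by (3.2.ii). By (3.4), the function $\psi(p)=\lim_{n\to\mathcal U}\chi_n[p]$ satisfies (4.3.iii).

Suppose that some $\sigma$ does not force $Z_e^\infty$. By (3.3) there is a large tree $\mathcal T$ at $\sigma$ whose branches avoid $Z_e^\infty$. No member of $\mathcal T$ lies in $Z_e$, so by (3.3) again each member forces the complement of every $C_{e,m}$. By (3.2.iv), $\sigma$ forces the complement of $\bigcup_mC_{e,m}$. This is impossible, because that union contains $X$. ∎

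We now come to the construction of the second clock. Let $\psi$ be a function from stems to $\mathbb Z/2$, and let $t\ge j$. We say that block $t$ is *$j$-quiet* for $x\in\mathbb N^{\mathbb N}$ if
$$\psi\big(x|(\Delta_t+j+1)\big)=\psi\big(x|\Delta_t\big).$$
In words, reading rows $0,\ldots,j$ of that block has no net effect on $\psi$.

Let $Q_j$ be the Borel set of those $x$ for which all but finitely many blocks are $j$-quiet. For $x\in Q_j$, let $\tau_j(x)$ be the least $t\ge j$ such that every block from $t$ on is $j$-quiet for $x$, and put
$$\kappa_j(x)=\psi\big(x|\Delta_{\tau_j(x)}\big).$$
Setting $\kappa_j=0$ off $Q_j$, we obtain a Borel function. The point of the next Lemma is that the required size of $j$ does not involve the entries of $w$.

**4.5. Lemma.** *Suppose that $\psi$ passes $e_k=(f,g,\varepsilon)$ at every initial segment of $w$ of length at least $L$. If $j\ge\max(k,L)$ and $w_f,w_g\in Q_j$, then*
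$$\kappa_j(w_f)+\kappa_j(w_g)=\varepsilon .$$

*Proof.* Put $x=w_f$ and $y=w_g$.

Assume first that $k\ge1$. For $t\ge j$, apply (4.1.ii) with $n=0$ and with $n=j+1$. This shows that $\psi(x|\Delta_t)=\psi(y|\Delta_t)$, and that block $t$ is $j$-quiet for $x$ exactly when it is so for $y$. Hence $\tau_j(x)=\tau_j(y)$ and $\kappa_j(x)=\kappa_j(y)$.

Assume next that $k=0$. By (4.1.i), for $t\ge j$ and $0\le n\le t+1$ we have
$$\psi\big(x|(\Delta_{t+1}+n)\big)=\psi\big(y|(\Delta_t+n)\big)+1.\tag{$\dagger$}$$
Taking $n=0$ and $n=j+1$, we see that block $t$ is $j$-quiet for $y$ exactly when block $t+1$ is $j$-quiet for $x$. Therefore
$$\tau_j(y)=\max\{j,\ \tau_j(x)-1\}.$$

If $\tau_j(x)>j$, the conclusion is $(\dagger)$ with $t=\tau_j(x)-1$ and $n=0$.

If $\tau_j(x)=j$, then $\tau_j(y)=j$, and block $j$ is $j$-quiet for $x$. Since $\Delta_j+j+1=\Delta_{j+1}$, we get
$$\kappa_j(x)=\psi(x|\Delta_j)=\psi(x|\Delta_{j+1})\overset{(\dagger)}=\psi(y|\Delta_j)+1=\kappa_j(y)+1.\qquad∎$$

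**4.6. Lemma.** *If $(Z_e)$ is a regular family, then so is the family*
$$Z_e'=\{\sigma:\sigma v\in Z_e\text{ for almost all }v\},$$
*and $Z_e\subseteq Z'_e$.*

*Proof.* The inclusion expresses the persistence of $Z_e$, and it gives (4.3.i) and (4.3.ii) for the new family. To prove (4.3.iii), let $\psi$ be as in (4.3.iii) for $(Z_e)$, and construct $Q_j$ and $\kappa_j$ from $\psi$.

We claim that every stem $p$ forces $Q_j$. Put $k=j+1$, and choose a stem $\sigma$ with $\sigma_{f_k}=p$. Let $w\in Z_{e_k}^\infty$, $x=w_{f_k}$ and $y=w_{g_k}$. By (4.1.iii) and (4.1.ii), for all large $t$,
$$\psi\big(x|(\Delta_t+k)\big)=\psi(y|\Delta_t)=\psi(x|\Delta_t).$$
Thus $x\in Q_j$. By (4.3.ii) it follows that $\sigma$ forces $\{w:w_{f_k}\in Q_j\}$. In view of (3.2.v), $p$ cannot force the complement of $Q_j$, and the claim follows from (3.3).

Now let $e=e_k=(f,g,\varepsilon)$ and $\sigma\in Z'_e$. By (3.2.ii–iii), $\sigma$ forces the set of those $w$ whose initial segments of length greater than $|\sigma|$ all lie in $Z_e$. By the claim and (3.2.v), it also forces $\{w:w_f,w_g\in Q_j\}$ for each $j$. So (4.5) and (3.4) give
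$$\kappa_j[\sigma_f]+\kappa_j[\sigma_g]=\varepsilon,\qquad\forall\, j\ge\max(k,|\sigma|+1).$$
Consequently $\psi'(p)=\lim_{j\to\mathcal U}\kappa_j[p]$ passes every $e$ at every $\sigma\in Z'_e$. ∎

**4.7. Theorem.** *There is no clock.*

*Proof.* Otherwise there is a regular family, by (4.4). The union of a nonempty chain of regular families is regular. Indeed, (4.3.i) and (4.3.ii) are clear, while (4.3.iii) follows from compactness of the space of functions from stems to $\mathbb Z/2$.

By Zorn's Lemma there is a maximal regular family $(Z_e)$, and by (4.6) we have $Z'_e=Z_e$. So if $\sigma\notin Z_e$, then $\sigma v\notin Z_e$ for almost all $v$. In other words, the complement of $Z_e$ is persistent.

No function passes $e_0$ at the empty stem, since $\psi(\emptyset)+\psi(\emptyset)\ne1$. Hence $\emptyset\notin Z_{e_0}$, and by (3.2.iii) some large tree at $\emptyset$ is disjoint from $Z_{e_0}$. Its branches avoid $Z_{e_0}^\infty$, contradicting (4.3.ii). ∎

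## 5. A counter-example

We may now prove our main result.

**5.1. Theorem.** *The orbit relation $R$ of the polymorphism given by $S=HV$ and $T=V$ is an increasing union of hypersmooth Borel equivalence relations, and it is not hypersmooth. In fact $R|_X$ is not hypersmooth.*

*Proof.* The first assertion is (2.1). Suppose that $R|_X$ is the union of an increasing sequence of smooth relations $E_n$. Let $\varphi_n$ be a Borel map on $X$ whose fibers are the $E_n$-classes.

By the Jankov–von Neumann Theorem [7, 18.1], a Borel map between standard Borel spaces has a right inverse, defined on its range, which is measurable in our sense. Let $s_n$ be such an inverse for $\varphi_n$, and put
$$\chi_n(x)=c\big(x,\,s_n(\varphi_n(x))\big)\bmod 2,\qquad x\in X,$$
with $\chi_n=0$ off $X$. These functions are measurable.

If $x\mathrel{E_n}y$, then the cocycle identity gives $\chi_n(x)+\chi_n(y)\equiv c(x,y)\pmod2$. By (4.1) the $\chi_n$ therefore form a clock, contradicting (4.7). ∎

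The argument of (2.2) also defines a $\mathbb Z^2$-valued cocycle on the restriction to $X$ of the relation generated by both $H$ and $V$. Using its first coordinate in the proof above, one recovers the existence of two commuting maps with a non-hypersmooth orbit relation [2], [13].

Our action also has the property which the *coherence* of [4, 2.4 and 2.7] is meant to express. Integrating the erased coordinates against a product measure gives transfer operators, and the associated conditional expectations commute by Fubini's Theorem.

## 6. Configurations of controlled growth

We now identify large sets on which $R$ is hypersmooth. Every row of a point of $X$ tends to infinity, and all but finitely many of its rows are strictly increasing. For $\beta\in\mathbb N^{\mathbb N}$ and $x\in X$, let
$$\pi_m^\beta(x)=\big|\{i:x(i,m)\le\beta(m)\}\big|,\qquad D_\beta=\{x\in X:\sup_m\pi^\beta_m(x)=\infty\}.$$

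**6.1. Proposition.** *The set $D_\beta$ is invariant under $R|_X$. The relation $R|_{D_\beta}$ has a witness $\varphi^\beta_n(x)$ which is Borel jointly in $\beta$ and $x$.*

*Proof.* We omit $\beta$ from the notation. Call $m$ a *record* for $x\in D_\beta$ if $\pi_m(x)>\pi_{m'}(x)$ for all $m'<m$. There are infinitely many records. Define
$$\varphi_n(x)=\big(m,\ V^mH^{\pi_m(x)}(x)\big),$$
where $m$ is the first record for $x$ with $m\ge n$. If $\varphi_n(x)=\varphi_n(y)$ for some $n$, then $x\mathrel Ry$.

Conversely, let $x,y\in X$ satisfy $V^kH^a(x)=V^kH^b(y)$. Put $u_m=\pi_m(x)-a$ and $v_m=\pi_m(y)-b$. Choose $m_0\ge k$ such that the rows of $x$ and $y$ are increasing from $m_0$ on. Then
$$\max(u_m,0)=\max(v_m,0),\qquad\forall\, m\ge m_0 .$$
This proves the invariance of $D_\beta$.

If $x\in D_\beta$, choose $m_1\ge m_0$ such that $u_{m_1}$ exceeds $0$ and all the $u_m$ and $v_m$ with $m<m_0$. Beyond $m_1$ the points $x$ and $y$ have the same records, and $u_m=v_m>0$ at each of them. At such a record,
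$$V^mH^{\pi_m(x)}(x)=H^{u_m}V^mH^a(x)=H^{v_m}V^mH^b(y)=V^mH^{\pi_m(y)}(y).$$
So $\varphi_n(x)=\varphi_n(y)$ for all $n>m_1$. ∎

**6.2. Corollary.** *For every Borel probability measure $\mu$ on $X$ there is an invariant conull Borel set on which $R$ is hypersmooth.*

*Proof.* Choose $\beta(m)$ so large that $\mu\{\pi^\beta_m\ge m\}\ge1-2^{-m}$. Then $D_\beta$ is conull, by the Borel–Cantelli Lemma. ∎

## 7. The complexity of hypersmoothness

In this section a *tree* is a nonempty set of stems closed under initial segments. Enumerate the stems as $\sigma_0,\sigma_1,\ldots$, listing each after its proper initial segments, so that $|\sigma_i|\le i$. The trees then form a closed subset of $2^{\mathbb N}$. We give ill-founded trees, and nodes lying on an infinite branch, the rank $\infty$.

Two standard facts will be used.

* Every coanalytic subset of a zero-dimensional Polish space is the preimage of the set of well-founded trees under a continuous map [7, 32.B].
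* The Borel subsets of a standard Borel space can be coded by a coanalytic subset of $2^{\mathbb N}$, in such a way that membership in the coded set is given, for valid codes, by both an analytic and a coanalytic condition [7, 35.5].

For a tree $P$, let
$$B(P)=X\cap\bigcap_{\beta\in[P]}D_\beta .$$

**7.1. Lemma.** *The set $\{(P,x):x\in B(P)\}$ is Borel, and $R|_{B(P)}$ is hypersmooth if and only if $P$ has an infinite branch.*

*Proof.* Let $b_{K,x}(m)$ be the $(K+1)$-st smallest entry of row $m$ of $x$, counted with multiplicity. Then $\pi^\beta_m(x)\le K$ exactly when $\beta(m)<b_{K,x}(m)$. So a point $x\in X$ lies outside $B(P)$ if and only if, for some $K$, a branch of $P$ lies below $b_{K,x}$. By König's Lemma this says that $P$ has nodes of every length lying below $b_{K,x}$, which is a Borel condition.

If $P$ has a branch, we apply (6.1). Otherwise $B(P)=X$, and we apply (5.1). ∎

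A map $\eta:U\to Y$ between trees will be called *monotone* if it preserves lengths and inclusions. If one exists, then $\operatorname{rank}U\le\operatorname{rank}Y$. If $Y$ is ill-founded, one always exists, since $U$ may be mapped along a branch.

**7.2. Lemma.** *Let $U$ be a well-founded tree. For trees $Y$ with $\operatorname{rank}Y\ge\operatorname{rank}U$, a monotone map $U\to Y$ may be chosen as a Borel function of $Y$.*

*Proof.* Put $\eta(\emptyset)=\emptyset$. Recursively, let $\eta(\sigma v)$ be the first immediate successor of $\eta(\sigma)$ whose rank in $Y$ is at least the rank of $\sigma v$ in $U$. It exists because the rank of $\eta(\sigma)$ is at least that of $\sigma$. For a fixed countable ordinal $\alpha$, the condition that a given node have rank at least $\alpha$ in $Y$ is Borel in $Y$. ∎

**7.3. Theorem.** *For every $\mathbf\Sigma^1_2$ set $A\subseteq2^{\mathbb N}$ there is a Borel family $(E_s)_{s\in2^{\mathbb N}}$ of equivalence relations on $2^{\mathbb N}\times X$ such that*

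(i) *each $E_s$ is an increasing union of hypersmooth relations,*

(ii) *each set $\{r\}\times X$ is $E_s$-invariant, and the restriction of $E_s$ to it is hypersmooth, and*

(iii) *$E_s$ is hypersmooth if and only if $s\in A$.*

*Proof.* Choose trees $U_{s,u}$, depending continuously on $s\in2^{\mathbb N}$ and $u\in\mathbb N^{\mathbb N}$, such that $s\in A$ exactly when $U_{s,u}$ is well-founded for some $u$.

A Borel subset of $2^{\mathbb N}\times X\times\mathbb N\times\mathbb N$ is the same as a sequence of Borel maps $\Phi_n:2^{\mathbb N}\times X\to2^{\mathbb N}$. Let $W$ be the set of pairs $(P,r)$ such that $r$ codes such a sequence, and the maps $\Phi_n(r,\cdot)$ form a witness for $R|_{B(P)}$. Here $r$ serves both as the code and as the argument.

The set $W$ is coanalytic. So there are trees $Y_{P,r}$, continuous in $(P,r)$, such that $(P,r)\in W$ exactly when $Y_{P,r}$ is well-founded. By (7.1),
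$$Y_{P,r}\text{ is well-founded}\ \Longrightarrow\ P\text{ has an infinite branch}.\tag{$\ddagger$}$$

By means of a homeomorphism, regard each $\beta\in\mathbb N^{\mathbb N}$ as a pair $(u,\eta)$, where $u\in\mathbb N^{\mathbb N}$ and $\eta$ is a map from stems to stems. Let $F$ be the set of quadruples $(s,r,P,\beta)$ for which $\eta$ restricts to a monotone map $U_{s,u}\to Y_{P,r}$. This set is closed. It is nonempty, because $Y_{P,r}$ is ill-founded whenever $P$ is well-founded.

We claim that there are trees $P_{s,r}$, continuous in $(s,r)$, such that
$$[P_{s,r}]=\{\beta:(s,r,P_{s,r},\beta)\in F\}.\tag{$\star$}$$
Put $\sigma_i$ in $P_{s,r}$ if and only if there is some $(s',r',P',\beta)\in F$ such that $\beta$ extends $\sigma_i$, and $s',r',P'$ agree with $s,r,P_{s,r}$, respectively, in their first $|\sigma_i|$ bits. Since $|\sigma_i|\le i$, this is a legitimate recursion on $i$. It defines a tree, each bit of which depends on finitely many bits of $s$ and $r$. Equation $(\star)$ holds because $F$ is closed.

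Write $Y(s,r)$ for $Y_{P_{s,r},r}$. If this tree is ill-founded, then $P_{s,r}$ has a branch by $(\star)$. If it is well-founded, then $P_{s,r}$ has a branch by $(\ddagger)$. Applying $(\star)$ to such a branch, we see that for all $s$ and $r$
$$\exists\,u,\quad\operatorname{rank}U_{s,u}\le\operatorname{rank}Y(s,r).\tag{$\star\star$}$$

Now declare that $(r,x)\mathrel{E_s}(r',y)$ if $r=r'$ and either $x=y$, or else $x,y\in B(P_{s,r})$ and $x\mathrel Ry$. This is a Borel family by (7.1). Replacing $R$ by $R_k$ proves (i). Since every $P_{s,r}$ has a branch, (7.1) gives (ii).

Suppose that $E_s$ is hypersmooth, and let $r$ be a code for a witness with values in $2^{\mathbb N}$. Then $(P_{s,r},r)\in W$, so $Y(s,r)$ is well-founded. By $(\star\star)$ some $U_{s,u}$ is well-founded, whence $s\in A$.

Conversely, let $s\in A$, and choose $u_0$ such that $U_{s,u_0}$ has the least possible rank. This tree is well-founded, and by $(\star\star)$ its rank is at most that of $Y(s,r)$, for every $r$. By (7.2) and $(\star)$ there is then a Borel map $r\mapsto\beta_r\in[P_{s,r}]$. We have $B(P_{s,r})\subseteq D_{\beta_r}$, so by (6.1) the maps
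$$(r,x)\longmapsto\begin{cases}\big(r,0,\varphi_n^{\beta_r}(x)\big),&\text{if }x\in B(P_{s,r}),\\ (r,1,x),&\text{otherwise,}\end{cases}$$
form a witness for $E_s$. ∎

For any Borel family of equivalence relations, the existence of a code for a witness is a $\mathbf\Sigma^1_2$ condition on the parameter. Thus (7.3) says that hypersmoothness is $\mathbf\Sigma^1_2$-complete, even among increasing unions of hypersmooth relations.

**7.4. Corollary.**

(i) *There is a Borel equivalence relation on $2^{\mathbb N}\times X$ which leaves each $\{r\}\times X$ invariant and is hypersmooth on it, but which is not hypersmooth.*

(ii) *There is no countable family of non-hypersmooth Borel equivalence relations such that every non-hypersmooth Borel equivalence relation admits a Borel reduction from one of its members.*

*Proof.* Apply (7.3) to a $\mathbf\Sigma^1_2$ set $A$ whose complement is not $\mathbf\Sigma^1_2$. Any $s\notin A$ gives (i).

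If there were a family as in (ii), then $s\notin A$ would be equivalent to the existence of a Borel reduction of one of its members to $E_s$. Quantifying over codes for the reduction, we would conclude that the complement of $A$ is $\mathbf\Sigma^1_2$. ∎
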